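\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sX}{\mathsf{X}}
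\newcommand{\FS}{\mathrm{FS}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\Div}{\mathrm{Div}^1_E}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Igs}{Igs}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\RigDA}{RigDA}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Congruence relations for the Weil--Deligne group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Eichler--Shimura relations at \(p\) for the \(\ell\)-adic cohomology of abelian type Shimura varieties, at any level and for every prime \(\ell\), including \(\ell=p\). We then extend them from the Weil group to the monodromy operator. At parahoric level, the monodromy is bounded by that of the Deligne--Langlands parameter, and the \(p\)-adic cohomology is semistable over an explicit extension of the reflex field. At very special level it is crystalline over that extension.
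\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let \((\sG,\sX)\) be a Shimura datum of dimension \(d\) with Hodge cocharacter \(\mu\). Let \(E\) be the completion of its reflex field at a place above \(p\), and put \(G=\sG_{\Qp}\). The cocharacter \(-\mu\) determines a representation \(V\) of \(\widehat G\rtimes W_E\), and we set \(r=V\otimes|\cdot|^{-d/2}\). Following Langlands and Kottwitz \cite{Kot}, one expects the part of the cohomology on which \(G(\Qp)\) acts through \(\pi\) to be assembled from pieces of the Weil--Deligne representation \(r\circ\phi_\pi\). The congruence relation conjectured by Blasius--Rogawski \cite{BR} reflects this: Frobenius should be a root of its characteristic polynomial on \(r\circ\phi_\pi\).

At hyperspecial level this was proved for Hodge type data by Wu \cite{Wu}, after many earlier cases. Daniels--van Hoften--Kim--Zhang \cite{DHKZ1} used Igusa stacks and the work of Fargues--Scholze \cite{FS} to treat deeper levels, and van den Hove \cite{vdH} obtained an explicit relation at Iwahori level for ramified groups. The strongest result we know of is the extension to abelian type in \cite[Theorems 5.5.10 and 5.6.6]{DHKZ2}.

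These theorems require \(\ell\neq p\), and the integral ones assume \(\ell\nmid|\pi_0Z(G)|\). Moreover, they only see the semisimplification of \(\phi_\pi\), so for the monodromy operator they give no more than \(N^{\dim V}=0\). In this paper we remove both conditions on \(\ell\), and we prove a congruence relation for \(N\).

\subsection{Eichler--Shimura relations with monodromy}

Assume that \((\sG,\sX)\) is of abelian type, and fix a neat compact open subgroup \(K^p\subset\sG(\mathbb A_f^p)\). Let \(\ell\) be \emph{any} prime, and fix \(\iota\colon\overline\Q_\ell\cong\CC\). For \(K=K_pK^p\) put
\[\HH^i(K_p)=\iota\WD\bigl(\mathrm H^i_{\et}(\Sh_{K,\overline E},\overline\Q_\ell)\bigr),\qquad \HH^i=\varinjlim_{K_p}\HH^i(K_p).\]
Here \(\WD\) is the Weil--Deligne representation of Grothendieck if \(\ell\ne p\), and of Fontaine if \(\ell=p\). Let \(\widetilde E/E\) be the finite extension cut out by the Galois action on the weights of \(V\). It is unramified if \(G\) splits over an unramified extension.

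\begin{thm}\label{intro parahoric}
Let \(K_p\) be parahoric, and let \(\ell\) be any prime.
\begin{enumerate}
\item The inertia group \(I_{\widetilde E}\) acts trivially on \(\HH^i(K_p)\), and each lift of Frobenius is annihilated by its Hecke polynomial. In particular, \(\mathrm H^i_{\et}(\Sh_{K,\overline E},\Qp)\) is semistable over \(\widetilde E\).
\item Let \(\pi\) be irreducible with \(\pi^{K_p}\neq0\), and let \(\phi_\pi\) be its Deligne--Langlands parameter, with monodromy \(N_\pi\). If \(\pi\) is a subquotient of \(N^j\HH^i\), then \(r(N_\pi)^j\neq0\). If \(\rho\) is a Weil--Deligne representation such that \(\pi\boxtimes\rho\) is a subquotient of \(\HH^i\), then every indecomposable summand of the Frobenius semisimplification \(\rho^{\mathrm{Fss}}\) is a subquotient of \(r\circ\phi_\pi\).
\item If \(K_p\) is very special, then \(N=0\) on \(\HH^i(K_p)\). In particular, \(\mathrm H^i_{\et}(\Sh_{K,\overline E},\Qp)\) is crystalline over \(\widetilde E\).
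\end{enumerate}
\end{thm}

This is deduced from Theorem \ref{main}, which holds at arbitrary level. That theorem also gives the relation on \(R\Gamma(\Sh_{K,\overline E},\Lambda)\) for all \(\Z_\ell[\sqrt p]\)-algebras \(\Lambda\) and all \(\ell\neq p\).

For proper Shimura varieties the group \(I_{\widetilde E}\) in (1) is optimal (Proposition \ref{sharp}). This also shows that the unipotence statement in the arXiv version of \cite[Theorem 1.1]{vdH} has to be read with \(I_{\widetilde E}\) in place of \(I_E\).

The bound in (2) is attained whenever \(r\circ\phi_\pi\) itself occurs in the cohomology, as is expected for stable tempered automorphic representations. We prove no lower bound for \(N\). Upper bounds of a similar nature are known for the Galois representations attached to \(\mathrm{GL}_n\), by other methods \cite{Var}. For \(\ell\ne p\), part (3) is the cohomological counterpart of the triviality of unipotent monodromy on nearby cycles at very special level \cite{Zhu}. For \(\ell=p\) and good reduction, relations between algebraic cycles as in \cite{FC,Lee} can be applied to crystalline cohomology. Our proof uses no integral models beyond what enters the construction of Igusa stacks, and it applies to any Shimura datum that has such a stack.

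\subsection{Jacquet modules of Hecke operators}

The Igusa stack expresses \(\HH^i\) through a Hecke operator applied to a sheaf on \(\Bun_G\). To reach \(\ell=p\), we take this sheaf to be a Berkovich motive \cite{Sch1,Sch2}. The possibility of doing so is suggested in \cite[\S1.4]{DHKZ2}; see also \cite[Remark 2.1]{Sch2}. The bound on \(N\) comes from the following local statement, made precise in Theorem \ref{filtration}.

\begin{thm}
Let \(Q\subset G\) be a parabolic with Levi factor \(L\), and let \(\Ff\) be a motive on \(\Bun_G\). Apply a minuscule Hecke operator to \(\Ff\), and take the cohomology of the stalk at the trivial bundle. Its Jacquet module along \(Q\) has a filtration stable under \(L(\Qp)\), \(W_E\) and \(N\), whose graded pieces satisfy the congruence relations for the summands of \(V|_{\widehat L\rtimes W_E}\), in a prescribed order.
\end{thm}

We apply this to the parabolic attached to \(\pi\) by the Langlands classification. The operator \(N\) lowers weights, while the non-tempered part of \(\pi\) raises them as one goes deeper into the filtration. Hence only the tempered part of \(\pi\) can produce monodromy. The filtration is a form of the compatibility between Hecke operators and Eisenstein series, an idea due to Braverman--Gaitsgory \cite{BG} and developed on the Fargues--Fontaine curve in \cite[\S IX.7]{FS} and \cite{Ham}.

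\subsection{Outline}

Section \ref{Sec--Motives} sets up motives and their realizations. Section \ref{Sec--CH} proves the local congruence relation, and Section \ref{Sec--Jacquet} refines it on Jacquet modules. The monodromy is bounded in Section \ref{Sec--Monodromy}, and Shimura varieties enter in Section \ref{Sec--Congruence}. Appendix \ref{App} constructs the realizations.

\section{Motives and Weil--Deligne representations}\label{Sec--Motives}

Let \(C\) be a completed algebraic closure of \(\Qp\), with residue field \(k\), and let \(E\subset C\) be finite over \(\Qp\). If \(w\in W_{\Qp}\) induces \(x\mapsto x^{p^{\deg w}}\) on \(k\), we put \(|w|=p^{\deg w}\). A \emph{Weil--Deligne module} is a complex vector space with an action of the abstract group \(W_E\) and an endomorphism \(N\) satisfying \(wNw^{-1}=|w|N\). It is a \emph{Weil--Deligne representation} if it is finite-dimensional and an open subgroup of inertia acts trivially.

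For a small v-stack \(X\) over \(k\), let \(\Dd(X)\) be the category of Berkovich motives on \(X\) with \(\Q\)-coefficients. We use the following results from \cite[\S\S9--12]{Sch1} and \cite[\S\S2--3]{Sch2}.
\begin{itemize}
\item \(\Dd\) is a six-functor formalism with v-descent and excision. Analytifications of smooth varieties, Beauville--Laszlo maps, and classifying stacks \(B\Gamma\) of \(p\)-adic Lie groups are cohomologically smooth. For such a map \(f\), the functor \(f^*\) has a left adjoint \(f_\sharp\), and smooth base change holds.
\item \(\Dd(B\Gamma\times S)=D(\Gamma,\Q)\otimes\Dd(S)\) for \(S=\Spd k\) or \(\Spd C\). Here \(D(\Gamma,\Q)\) is the derived category of smooth representations.
\item \(\Dd(k)\) is the category \(\DA(k)\) of rational \'etale motives. The image of the pullback \(\xi\colon\Dd(k)\to\Dd(C)\) generates, and the right adjoint \(\xi_*\) identifies \(\Dd(C)\) with the modules over \(\xi_*\one=\one\oplus\one(-1)[-1]\). The second summand is given by the class \(\kappa\colon\one(-1)[-1]\to\one\) of \(p\in C^\times\).
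\end{itemize}

For a v-stack \(X\) over \(\Spd E\), put \(X^\natural=[(X\times\Spd k)/(\Frob_X\times1)^\Z]\). Thus \(\Div=(\Spd E)^\natural\) is the quotient of \(\Spd C\) by \(W_E\), where \(w\) acts by the \(k\)-linear automorphism \(\widetilde w=w\circ\Frob^{-\deg w}\). The absolute Frobenius is an automorphism of the identity functor of the site, so there is a canonical monoidal isomorphism \(\Frob^*\cong\mathrm{id}\). Consequently, the pullback \(A_C\) of any \(A\in\Dd(\Div)\) has a Weil descent datum \(w^*A_C\cong\widetilde w^*A_C\cong A_C\).

For a smooth variety \(X/E\), let \(f\colon(X^\diamondsuit)^\natural\to\Div\) be the projection, and put \(h(X)=f_*\one\). This is the dual of \(f_\sharp\one\). The latter commutes with base change, and it is dualizable because its pullback to \(C\) comes from a compact algebraic motive. So \(h(X)_C\) is the cohomological motive of \(X_C\). Since \(W_E\) acts on \(X_C^\diamondsuit\) by \((1\times w)\circ\Frob^{-\deg w}\), its descent datum is the usual Galois one. We write \(h(\mathbb P^1)=\one\oplus\LL[-2]\).

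\begin{dfn}\label{realization}
A \emph{Weil--Deligne realization} is a symmetric monoidal cohomological functor \(\Rr=(\Rr^i)_i\) from \(\Dd(C)\) to graded complex vector spaces, commuting with direct sums. It comes with monoidal isomorphisms \(u_w\colon\Rr\to\Rr\circ w^*\) for \(w\in W_{\Qp}\), compatible with composition, and with a natural \(\otimes\)-derivation \(N\) such that \(u_wN=|w|Nu_w\), all commuting with shifts. For \(A\in\Dd(\Div)\), these data make \(\Rr^i(A):=\Rr^i(A_C)\) a Weil--Deligne module. We require that
\begin{enumerate}
\item[(a)] \(W_E\) acts trivially on \(\Rr^i(A)\) if \(A\) is pulled back from \(\Dd(k)\);
\item[(b)] \(\Rr^i(M_C)\) is a Weil--Deligne representation if \(M\) is a compact rigid analytic motive over \(E\).
\end{enumerate}
\end{dfn}

The next result is proved in Appendix \ref{App}.

\begin{prop}\label{existence}
For every prime \(\ell\) and every \(\iota\), there is a Weil--Deligne realization with isomorphisms \(\Rr^i(h(X))\cong\iota\WD(\mathrm H^i_{\et}(X_{\overline E},\overline\Q_\ell))\), functorial in smooth varieties \(X/E\).
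\end{prop}

We fix this realization from now on. Note that \(\Rr(\LL)=|\cdot|^{-1}\). To turn elements of \(W_E\) into endomorphisms of motives we use nearby cycles, in Ayoub's description by the logarithm motive \cite{Ayo}; compare \cite{BGV}.

\begin{lem}\label{nearby}
There is a colimit-preserving, \(\Dd(k)\)-linear, symmetric monoidal functor \(\Psi\colon\Dd(C)\to\Dd(k)\) with compatible isomorphisms \(\Psi\widetilde w^*\cong\Psi\). Thus \(W_E\) acts on \(\Psi A_C\) for \(A\in\Dd(\Div)\). There is a natural isomorphism \(\Rr^i(A)\cong\Rr^i(\xi\Psi A_C)\), under which the action of \(W_E\) on the left is induced by its action on \(\Psi A_C\).
\end{lem}
\begin{proof}
Let \(\Kk\) be the cofibre of \(\kappa\), and let \(\Ll=\varinjlim_j\operatorname{Sym}^j\Kk\) be the commutative algebra obtained from \(\one\) by killing \(\kappa\). Both come from motives over \(\Qp\), so \(\widetilde w^*\Ll\cong w^*\Ll\cong\Ll\). As \(\xi_*\one\) is the free commutative algebra on \(\one(-1)[-1]\), we have \(\xi_*\Ll=\one\). Hence \(M\mapsto\xi M\otimes\Ll\) is an equivalence from \(\Dd(k)\) to \(\Ll\)-modules. Define \(\Psi\) by
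\begin{equation}\label{log}
\xi\Psi M\otimes\Ll\cong M\otimes\Ll.
\end{equation}
It has the stated formal properties.

By (b), \(\Rr(\Kk)\) is an extension of \(|\cdot|^{-1}\) by the trivial character, on which inertia acts through a finite group. So it splits uniquely as a representation of \(W_E\). Thus \(\Rr(\Ll)=\CC[y]\), with \(y\) an eigenvector of \(W_E\). Applying \(\Rr\) to \eqref{log} and reducing modulo \(y\) gives a \(W_E\)-equivariant isomorphism \(\Rr(\xi\Psi A_C)\cong\Rr(A_C)\). By (a), the action on the source is the one induced from \(\Psi A_C\).
\end{proof}

For \(A\in\Dd(B\Gamma\times\Div)\), the underlying motive over \(C\) is the colimit of its invariants under compact open subgroups, and these are direct summands. So \(\Rr^i(A)\) is a smooth \(\Gamma\)-representation in Weil--Deligne modules.

Let \(Q=LU\) be a parabolic of a reductive group over \(\Qp\). We write \(\delta=|2\rho_U|\) for its modulus character, and \(J_Q(M)=M_{U(\Qp)}\otimes\delta^{-1/2}\) for the normalized Jacquet functor, which is exact.

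\begin{lem}\label{coinvariants}
Let \(\beta\colon BQ(\Qp)\times\Div\to BL(\Qp)\times\Div\) be the projection. Then \(\Rr^i(\beta_!A)\cong J_Q(\Rr^iA)\otimes\delta^{-1/2}\).
\end{lem}
\begin{proof}
The map \(\beta\) is cohomologically smooth, and its dualizing sheaf is a character of \(Q(\Qp)\), necessarily trivial on \(U(\Qp)\) \cite[\S5]{HM}. So \(\beta_!=\beta_\sharp\otimes\epsilon\) for a character \(\epsilon\) of \(L(\Qp)\). Over \(C\), the functor \(\beta_\sharp\) takes \(U(\Qp)\)-coinvariants. This is a sequential colimit of averaging projectors, and therefore commutes with \(\Rr^i\).

It remains to find \(\epsilon\). For the section \(s\) of \(\beta\) given by \(L\subset Q\), we have \(\beta_!s_!\one=\one\) and \(s_!\one=C_c^\infty(U(\Qp))\). Integration identifies the coinvariants of the latter with \(\delta\). Hence \(\epsilon=\delta^{-1}\).
\end{proof}

\section{The Cayley--Hamilton identity for Hecke operators}\label{Sec--CH}

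Let \(G/\Qp\) be any reductive group, and let \(\oo\) be a \(W_E\)-orbit of conjugacy classes of minuscule cocharacters. Let \(\Gr_\oo\to\Spd E\) be the corresponding union of Schubert cells, where the cell of \(\lambda\) is the orbit of \(\lambda(\varpi)\) for a uniformizer \(\varpi\) of \(B_{\mathrm{dR}}^+\). It is a disjoint union of flag varieties of the same dimension \(d_\oo\).

Let \(V_\oo\) be the direct sum of the corresponding minuscule representations of \(\widehat G\), with \(W_E\) permuting a set of highest weight vectors. Put \(r_\oo=V_\oo\otimes|\cdot|^{-d_\oo/2}\). Translating the highest weight vectors by Tits lifts of minimal length coset representatives, we see that
\begin{equation}\label{basis}
V_\oo\text{ has a basis of weight vectors which is permuted by }W_E.
\end{equation}

The stack \(Y_\oo=[\Gr_\oo/G(\Qp)]^\natural\) classifies modifications \(\Ee_1\dashrightarrow\Ee_2\) of \(G\)-bundles, with \(\Ee_1\) trivial at all geometric points and \(\Ee_2\) in position \(\oo\) relative to \(\Ee_1\). It has projections
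\[BG(\Qp)\times\Div\xleftarrow{\ h_1\ }Y_\oo\xrightarrow{\ h_2\ }\Bun_G,\]
with \(h_1\) proper and \(h_2\) cohomologically smooth. For \(\Ff\in\Dd(\Bun_G)\) we study
\[M^i(\oo,\Ff):=\Rr^i(h_{1!}h_2^*\Ff).\]

We normalize Hecke operators in the same way: pull back along \(\Ee_2\) and push forward along \(\Ee_1\). Let \(\phi_\pi^\FS\) be the resulting semisimple parameter of an irreducible complex representation \(\pi\). It does not depend on an auxiliary prime \cite[Theorem 1.1]{Sch2}. It is compatible with parabolic induction, with twisting, and with class field theory, uniformizers corresponding to geometric Frobenii \cite[Theorem I.9.6]{FS}. So if \(\chi\) is a real linear combination of \(\Qp\)-rational characters of \(G\), and \(\lambda\) lies in a class of \(\oo\), then
\begin{equation}\label{twist}
r_\oo\circ\phi^\FS_{\pi\otimes|\chi|}\cong(r_\oo\circ\phi^\FS_\pi)\otimes|\cdot|^{\langle\chi,\lambda\rangle}.
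\end{equation}
The sign matters below, and we check it in Remark \ref{sign}.

\begin{dfn}
Let \(\Zz(G)\) be the Bernstein center of \(G(\Qp)\). For \(x\in\CC[W_E]\), the \emph{Hecke polynomial} \(H_{\oo,x}\in\Zz(G)[X]\) is the polynomial whose value at each irreducible \(\pi\) is \(\det(X-r_\oo\circ\phi_\pi^\FS(x))\).
\end{dfn}

We recall the motivic Hecke action from \cite[\S\S3--6]{Sch2}, base changed to \(\Div\). Tensor products of categories are taken over \(\Dd(k)\).
\begin{enumerate}
\item[(H1)] The Satake category \(\Sat\) is rigid symmetric monoidal and acts on \(\Dd(\Bun_G\times\Div)\). It contains the sheaf \(\Ss_\oo=\one[d_\oo]\) on \(\Gr_\oo\), which corresponds to \(r_\oo\). In particular, \(\wedge^{n+1}\Ss_\oo=0\) for \(n=\dim V_\oo\).
\item[(H2)] Over \((\Div)^2\), fusion gives an isomorphism commuting the Hecke operator of \(\Ss\) at the first leg with that of \(\Ss'\) at the second. On the diagonal, it is induced by the commutativity constraint \(c\) of \(\Sat\).
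\item[(H3)] The functor \(\Dd(\Bun_G)\otimes\Dd(C)^{\otimes I}\to\Dd(\Bun_G\times(\Spd C)^I)\) is fully faithful for finite \(I\), and an equivalence for \(|I|=1\).
\end{enumerate}

Pull back the action in (H1) to \(\Spd C\), and extend scalars along \(\Psi\). By (H3), this gives a monoidal functor \(\Ss\mapsto T_\Ss\) from \(\Sat\) to \(\Dd(k)\)-linear endofunctors of \(\Dd(\Bun_G)\). The group \(W_E\) acts on it by monoidal automorphisms. Now extend scalars in (H2) along \(\Psi\otimes\Psi\). This functor is invariant under \(W_E^2\), and it factors through restriction to the diagonal because \(\Psi\) is monoidal. We obtain
\begin{equation}\label{fusion}
c\circ(w\otimes1)=(1\otimes w)\circ c\colon T_\Ss T_{\Ss'}\to T_{\Ss'}T_\Ss.
\end{equation}

Let \(\Aa\) be the category with the same objects as \(\Sat\), whose morphisms \(\Ss\to\Ss'\) are the homotopy classes of maps \(f\colon T_\Ss\to T_{\Ss'}\) satisfying \(c\circ(f\otimes1)=(1\otimes f)\circ c\) on \(T_\Ss T_{\Ss''}\) for every \(\Ss''\). This is an additive rigid symmetric monoidal category receiving a tensor functor from \(\Sat\). By \eqref{fusion}, \(W_E\) acts on its objects.

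The trace in \(\Aa\) of \(w\) on \(\Ss\) is an endomorphism of the identity functor of \(\Dd(\Bun_G)\), namely an excursion operator. For \(J\subset G(\Qp)\) compact open, let \(P_J\) be the extension by zero of \(\operatorname{c-Ind}_J^{G(\Qp)}\one\). Its endomorphisms form the rational Hecke algebra of level \(J\). Evaluating on all \(P_J\), we get an element of \(\Zz(G)\). The last fact we need is the one underlying \cite[Theorem 1.2]{Sch2}.
\begin{enumerate}
\item[(H4)] The motivic excursion operators define the same elements of \(\Zz(G)\) as those of \cite{FS}. In particular, the trace of \(w\) on \(\Ss_\oo\) takes the value \(\tr(r_\oo\circ\phi_\pi^\FS(w))\) at \(\pi\).
\end{enumerate}

Deducing congruence relations from a tensorial Cayley--Hamilton identity is an idea of V.~Lafforgue \cite[\S7]{Laf}; see also \cite{XZ,Kos}. We use a version without denominators. Write \(\Ss=\Ss_\oo\), and let \(m_j\colon\Ss\otimes\wedge^j\Ss\to\wedge^{j+1}\Ss\) and \(\Delta_j\colon\wedge^{j+1}\Ss\to\Ss\otimes\wedge^j\Ss\) be the product and the coproduct.

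\begin{lem}\label{CH}
Let \(x_j\in\End_\Aa(\wedge^j\Ss)\) satisfy \(x_0=1\), \(x_1=x\) and \(\Delta_jx_{j+1}=(x\otimes x_j)\Delta_j\). Then \(\sum_{j=0}^n(-1)^j\tr(x_j)x^{n-j}=0\).
\end{lem}
\begin{proof}
Let \(B_j\in\End_\Aa(\Ss)\) be the partial trace of \((1\otimes x_j)\Delta_jm_j\) over \(\wedge^j\Ss\). Then \(B_0=1\), and \(B_n=0\) since \(\wedge^{n+1}\Ss=0\). Separating the first term of the coproduct gives
\[\Delta_jm_j=1-(1\otimes m_{j-1})(c\otimes1)(1\otimes\Delta_{j-1}).\]
By cyclicity of the partial trace, \(\tr(x_j)-B_j\) is the partial trace over the last two factors of the endomorphism \((1\otimes\Delta_{j-1}x_jm_{j-1})(c\otimes1)\) of \(\Ss\otimes\Ss\otimes\wedge^{j-1}\Ss\). We have \(\Delta_{j-1}x_jm_{j-1}=(x\otimes x_{j-1})\Delta_{j-1}m_{j-1}\). So tracing out the third factor leaves \((1\otimes xB_{j-1})c\), and tracing out the second leaves \(xB_{j-1}\). Thus \(B_j=\tr(x_j)-xB_{j-1}\), and the lemma is the equation \(B_n=0\).
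\end{proof}

\begin{prop}\label{local ES}
For all \(\Ff\in\Dd(\Bun_G)\) and \(x\in\CC[W_E]\), we have \(H_{\oo,x}(x)=0\) on \(M^i(\oo,\Ff)\).
\end{prop}
\begin{proof}
The assertion is polynomial in \(x\), so we may assume \(x\in\Q[W_E]\). Apply Lemma \ref{CH} with \(x_j\) the restriction of \(x^{\otimes j}\) to the summand \(\wedge^j\Ss\) of \(\Ss^{\otimes j}\). By Newton's identities and (H4), the traces \((-1)^j\tr(x_j)\) induce the coefficients of \(H_{\oo,x}\) in \(\Zz(G)\).

Let \(A\) be the motive on \(\Div\) underlying \(h_{1!}h_2^*\Ff\). The stalk of \(T_\Ss\Ff\) at the trivial bundle is \(\Psi A_C[d_\oo]\). Its \(J\)-invariants form the mapping object from \(P_J\) to \(T_\Ss\Ff\) in \(\Dd(k)\). On this object, \(\tr(x_j)\) may be computed on \(P_J\), so it acts through its image in \(\Zz(G)\). Hence \(H_{\oo,x}(x)\) vanishes on \((\Psi A_C)^J\) for every \(J\), and Lemma \ref{nearby} concludes.
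\end{proof}

\begin{rmk}\label{integral}
Let \(\ell\ne p\), and let \(\Lambda\) be \(\Z_\ell[\sqrt p]\) or its reduction modulo a power of \(\ell\). By \cite[\S IX.2]{FS}, the Hecke action on \(D_{\mathrm{lis}}(\Bun_G,\Lambda)\) exists and satisfies \eqref{fusion}, with no condition on \(\ell\). For \(w\in W_E\), apply Lemma \ref{CH} with \(x_j\) the action of \(w\) on the Hecke operator of \(\wedge^jr_\oo\). It follows that \(H_{\oo,w}\) has coefficients in the Bernstein center over \(\Z_\ell[\sqrt p]\). As in the proof above, for torsion \(\Lambda\) and any \(\Ff\), the element \(H_{\oo,w}(w)\) vanishes on the derived \(J\)-invariants of \((h_{1!}h_2^*\Ff)_C\), for every compact open \(J\).
\end{rmk}

\section{A filtration on Jacquet modules}\label{Sec--Jacquet}

Let \(\eta\) be a single minuscule conjugacy class of \(G\), defined over \(E\). We abbreviate \(V=V_\eta\), \(r=r_\eta\) and \(d=d_\eta\). Let \(Q=LU\) be a parabolic over \(\Qp\). Over \(\overline\Q_p\), choose a maximal torus of \(L\) and a Borel subgroup of \(Q\) containing it.

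Let \(\nu\) be a real linear combination of \(\Qp\)-rational characters of \(L\). We assume that \(\nu\) is \emph{strictly dominant}, meaning that \(\langle\nu,\alpha^\vee\rangle>0\) for all roots \(\alpha\) in \(U\). For \(t\in\R\), let \(r^t\subset r\) be the sum of the weight spaces of those \(\lambda\) with \(\langle\nu,\lambda\rangle=t\). This is a representation of \(\widehat L\rtimes W_E\). Let \(H^t_x\in\Zz(L)[X]\) be the polynomial with value \(\det(X-r^t\circ\phi^\FS_\tau(x))\) at \(\tau\).

\begin{thm}\label{filtration}
For every \(\Ff\in\Dd(\Bun_G)\), the module \(J_QM^i(\eta,\Ff)\) has a finite decreasing filtration indexed by \(t\in\R\), stable under \(L(\Qp)\), \(W_E\) and \(N\), such that \(H_x^t(x)=0\) on \(\operatorname{gr}^t\) for all \(x\in\CC[W_E]\).
\end{thm}

The \(Q\)-orbits \(Z_\lambda\) in the flag variety \(\Gr_\eta\) are indexed by the weights \(\lambda\) of \(V\) modulo the Weyl group of \(L\). We view these as minuscule conjugacy classes of \(L\). For a \(W_E\)-orbit \(\oo\) of such classes, let \(Z_\oo\) be the union of the corresponding \(Z_\lambda\). By \eqref{basis}, we have \(V|_{\widehat L\rtimes W_E}=\bigoplus_\oo V_\oo\).

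Given \(\oo\), choose \(\lambda\) in one of its classes. Let \(a\) and \(b\) be the numbers of roots \(\alpha\) in \(U\) with \(\langle\alpha,\lambda\rangle=1\) and \(\langle\alpha,\lambda\rangle=-1\), respectively. The tangent space of \(\Gr_\eta\) at \(\lambda(\varpi)\) is the sum of the root spaces with \(\langle\alpha,\lambda\rangle=1\). So the fibres of \(Z_\lambda\to\Gr_{L,\lambda}\), which are \(U\)-orbits, are affine spaces of dimension \(a\), and
\begin{equation}\label{count}
d=d_\oo+a+b,\qquad\langle2\rho_U,\lambda\rangle=a-b.
\end{equation}

For a locally closed \(Q\)-stable subvariety \(Z\subset\Gr_\eta\) over \(E\), let \(A(Z)\in\Dd(BQ(\Qp)\times\Div)\) be the \(!\)-pushforward of the pullback of \(\Ff\) to \([Z/Q(\Qp)]^\natural\).

Consider \(\Bun_G\xleftarrow{\mathsf p}\Bun_Q\xrightarrow{\mathsf q}\Bun_L\). The map \(\mathsf p\) is representable in partially proper locally spatial diamonds, locally of finite dimension \cite[\S IV.4]{FS}. So all three stacks admit \(!\)-pushforward to the point, and hence \(\mathsf q_!\) is defined. Put \(\CT=\mathsf q_!\mathsf p^*\).

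\begin{lem}\label{stratum}
There is an isomorphism, compatible with \(L(\Qp)\), \(W_E\) and \(N\),
\[J_Q\Rr^i(A(Z_\oo))\cong M^{i-2b}(\oo,\CT\Ff)\otimes\delta^{1/2}\otimes|\cdot|^{-b}.\]
\end{lem}
\begin{proof}
A \(Q\)-bundle whose associated \(L\)-bundle is trivial is itself trivial v-locally, because the structure sheaf of the curve has no \(\mathrm H^1\) v-locally \cite[Proposition II.2.5]{FS}. Also, \(Z_\lambda\) is the intersection of \(\Gr_\eta\) with a connected component of the affine Grassmannian of \(Q\) \cite[\S VI.3]{FS}. Hence \([Z_\oo/Q(\Qp)]^\natural\) classifies modifications \(\Ee_1\dashrightarrow\Ee_2\) of \(Q\)-bundles which have type \(\eta\) as modifications of \(G\)-bundles, and whose associated modification of \(L\)-bundles lies in \(Y_\oo\). Remembering the latter together with \(\Ee_2\) defines a map
\[g\colon[Z_\oo/Q(\Qp)]^\natural\to Y_\oo\times_{h_2,\Bun_L,\mathsf q}\Bun_Q.\]

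Read the modification backwards, starting from \(\Ee_2\). Over the field of definition of the class of \(\lambda\), this exhibits \(g\) as a base change of \([Z_{-\lambda}/Q]\to[\Gr_{L,-\lambda}/Q]\). Here \(Z_{-\lambda}\subset\Gr_{-\eta}\), and \(Q\) is regarded as an algebraic group over the untilt. The target is the classifying stack of a connected algebraic group \(P\), and the fibre is an affine space of dimension \(b\). Its compactly supported motive is \(\LL^{\otimes b}[-2b]\). The automorphisms of this invertible object form the constant sheaf \(\Q^\times\), so \(P\) acts trivially on it. Therefore \(g_!\one\cong\LL^{\otimes b}[-2b]\).

With \(\beta\) as in Lemma \ref{coinvariants}, the projection formula and base change now give
\[\beta_!A(Z_\oo)\cong h_{1!}\,\mathrm{pr}_{1!}\,g_!\,g^*\,\mathrm{pr}_2^*\,\mathsf p^*\Ff\cong h_{1!}h_2^*(\CT\Ff)\otimes\LL^{\otimes b}[-2b].\]
Apply \(\Rr^i\) and Lemma \ref{coinvariants}.
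\end{proof}

\begin{proof}[Proof of Theorem \ref{filtration}]
Take \(\lambda\) to be \(L\)-dominant. By the closure relations for Bruhat cells, every orbit in the closure of \(Z_\lambda\) is of the form \(Z_{\lambda'}\), with \(\lambda-\lambda'\) a sum of positive coroots. Then \(\langle\nu,\lambda'\rangle\le\langle\nu,\lambda\rangle\). If equality holds, \(\lambda-\lambda'\) lies in the coroot lattice of \(L\). As both are minuscule, this forces \(Z_{\lambda'}=Z_\lambda\).

It follows that the union \(Z^{\ge t}\) of the orbits with \(\langle\nu,\lambda\rangle\ge t\) is open. Moreover, \(Z^{\ge t}\setminus Z^{>t}\) is the topological disjoint union of the \(Z_\oo\) with \(\langle\nu,\lambda\rangle=t\). Define \(\operatorname{Fil}^t\) as the image of \(J_Q\Rr^i(A(Z^{\ge t}))\) in \(J_QM^i(\eta,\Ff)\). By excision, \(\operatorname{gr}^t\) is a subquotient of the direct sum of the corresponding \(J_Q\Rr^i(A(Z_\oo))\).

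Apply Proposition \ref{local ES} to \(L\) and \(\CT\Ff\), and use Lemma \ref{stratum}. We find that on \(J_Q\Rr^i(A(Z_\oo))\), the element \(x\) is annihilated by the polynomial whose value at \(\tau\) is the characteristic polynomial of \(x\) on
\[(r_\oo\circ\phi^\FS_{\tau\otimes\delta^{-1/2}})\otimes|\cdot|^{-b}\cong(V_\oo\circ\phi_\tau^\FS)\otimes|\cdot|^{-d_\oo/2-\langle\rho_U,\lambda\rangle-b}=(V_\oo\circ\phi_\tau^\FS)\otimes|\cdot|^{-d/2}.\]
Here we used \eqref{twist} and \eqref{count}. The product of these polynomials is \(H^t_x\).
\end{proof}

\begin{rmk}\label{sign}
Lemma \ref{stratum} does not use \eqref{twist}, and it determines the sign there. Take \(G=\mathrm{GL}_2\), \(\Ff=\one\), and the open cell \(\mathbb A^1\subset\mathbb P^1\), for which \(\lambda\) is dominant and \(b=0\). The lemma gives \(M^2(\lambda,\CT\one)=\delta^{-1}\boxtimes|\cdot|^{-1}\). By Proposition \ref{local ES} for the torus, \(\lambda\circ\phi^\FS_{\delta^{-1}}=|\cdot|^{-1}\), in accordance with \eqref{twist}.
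\end{rmk}

\section{Monodromy and the Langlands classification}\label{Sec--Monodromy}

We keep \(G\) and \(\eta\). The \emph{exponent} of an irreducible smooth representation \(\rho_0\) of \(W_E\) is the real number \(e\) for which \(\rho_0\otimes|\cdot|^{-e}\) is bounded. The indecomposable Frobenius semisimple Weil--Deligne representations are the
\[\Sp_m(\rho_0)=\rho_0\oplus\rho_0|\cdot|\oplus\dots\oplus\rho_0|\cdot|^m,\]
where \(N\) maps each summand isomorphically onto the next and kills the last.

Let \(\pi\) be an irreducible representation of \(G(\Qp)\). By the Langlands classification \cite{Kon}, there is a triple \((Q,\sigma,\nu)\), unique up to conjugacy, such that \(\pi\) embeds into the normalized induction of \(\tau=\sigma\otimes|\nu|^{-1}\). Here \(\sigma\) is an irreducible tempered representation of \(L(\Qp)\), and \(\nu\) is strictly dominant. By Frobenius reciprocity, \(\tau\) is a quotient of \(J_Q\pi\).

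\begin{dfn}
Let \(m(\pi)\) be the difference between the largest and the smallest exponent in \(r\circ\phi^\FS_\sigma\).

We call \(\pi\) \emph{parametrized} if \(\phi_\sigma^\FS\) is the semisimplification of a parameter \(W_{\Qp}\times\mathrm{SL}_2\to{}^LL\) which is bounded on \(W_{\Qp}\). In that case, we twist this parameter by \(|\nu|^{-1}\) and compose it with \({}^LL\subset{}^LG\). We write the result in Weil--Deligne form as \(\phi_\pi\), with monodromy \(N_\pi\).
\end{dfn}

If \(\pi\) is parametrized, the representation theory of \(\mathrm{SL}_2\) shows that \(m(\pi)\) is the largest \(j\) with \(r(N_\pi)^j\ne0\). Conjecturally every \(\pi\) is parametrized. This holds whenever \(\phi^\FS\) is known to be compatible with a classical correspondence for the Levi subgroups of \(G\), as in \cite{HKW} and \cite[Theorem II]{DHKZ2}. At parahoric level it holds for all groups.

\begin{lem}\label{parahoric}
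Suppose \(\pi^{K_p}\ne0\) for a parahoric \(K_p\).
\begin{enumerate}
\item Up to conjugacy, \(\phi^\FS_\pi(\gamma)=1\rtimes\gamma\) for all \(\gamma\) in inertia. Moreover, \(\pi\) is parametrized, and \(\phi_\pi\) is its Deligne--Langlands parameter.
\item If \(K_p\) is very special, that is, special over \(\breve\Q_p\), then \(m(\pi)=0\).
\end{enumerate}
\end{lem}
\begin{proof}
(1) The cuspidal support of \(\pi\), and hence of \(\sigma\), is a weakly unramified character of a minimal Levi \(M\). By \cite[Proposition 4.4]{vdH} or \cite{Li}, \(\phi_\pi^\FS\) and \(\phi_\sigma^\FS\) are the Satake parameters of Haines \cite{Hai}. That is, they are obtained by twisting the semisimplified principal parameter of \(M\) by the cuspidal support. This gives the first claim.

A Langlands correspondence for the unipotent representations of any reductive group is constructed in \cite{Sol}, building on \cite{KL,Lus}. It matches tempered representations with bounded parameters. It is also compatible with weakly unramified twists, cuspidal supports and the Langlands classification. We compare it with Haines' parameters on \(L\).

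Since \(M\) is anisotropic modulo its center, it is of inner type A. So the parameter of its trivial character is the principal one, up to a bounded twist \(z\) central in \(\widehat M\). The parameter of the Steinberg representation of \(L\) is tempered, and its cuspidal support shows that its \(\mathrm{SL}_2\) is principal. This forces \(z\) to be central in \(\widehat L\), up to twisted conjugacy in the dual torus. We normalize the correspondence so that the Steinberg representation has the principal parameter, which means \(z=1\). The parameter of \(\sigma\) is then bounded, with semisimplification \(\phi_\sigma^\FS\).

(2) Now \(G\) is quasi-split \cite[Lemma 6.1]{Zhu}, and \(\pi\) is the unique constituent with \(K_p\)-fixed vectors of the principal series of a weakly unramified character \(\chi\). Choose \(\chi\) in its Weyl orbit so that \(|\chi|\) is dominant. Let \(Q'=L'U'\) be the standard parabolic for which \(|\chi|\) is a strictly dominant character of \(L'\). The unitary principal series of \(L'\) attached to \(\chi/|\chi|\) is a direct sum of tempered representations \(\sigma_j\). The intertwining integral from \(Q'\) to its opposite converges, and its image is the sum of the Langlands quotients attached to the \(\sigma_j\otimes|\chi|\).

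By \cite[Theorem 3.1]{Cas}, this integral multiplies the spherical vector by a product of rank one factors, indexed by the reduced relative roots \(\alpha\) in \(U'\). As \(K_p\) is very special, each rank one group is a Weil restriction of \(\mathrm{SL}_2\), of a ramified \(\mathrm{SU}_3\), or of an unramified \(\mathrm{SU}_3\) with its hyperspecial vertex. The factors are therefore
\[\frac{1-q_\alpha^{-1}z_\alpha}{1-z_\alpha}\qquad\text{or}\qquad\frac{(1-q_\alpha^{-2}z_\alpha)(1+q_\alpha^{-1}z_\alpha)}{1-z_\alpha^2},\]
with \(q_\alpha>1\) and \(|z_\alpha|<1\). They do not vanish, so \(\pi\) is one of these Langlands quotients. Hence \(\sigma\) is conjugate to some \(\sigma_j\), and \(\phi_\sigma^\FS\) is bounded.
\end{proof}

\begin{thm}\label{monodromy}
Let \(\Ff\in\Dd(\Bun_G)\). Assume that \(M=M^i(\eta,\Ff)\) is admissible, and that each of its vectors is fixed by an open subgroup of inertia. Let \(\pi\) be irreducible.
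\begin{enumerate}
\item If \(\pi\) is a subquotient of \(N^jM\), then \(j\le m(\pi)\).
\item Suppose that \(\pi\) is parametrized, and that \(\pi\boxtimes\rho\) is a subquotient of \(M\) for a Weil--Deligne representation \(\rho\). Then every indecomposable summand of \(\rho^{\mathrm{Fss}}\) is a subquotient of \(r\circ\phi_\pi\).
\end{enumerate}
\end{thm}
\begin{proof}
Let \((Q,\sigma,\nu)\) and \(\tau\) be as above. The representation \(J_QM\) is admissible, so it is the direct sum of its generalized eigenspaces for \(\Zz(L)\). Choose a compact open subgroup of \(L(\Qp)\) fixing a nonzero vector of \(\tau\). Let \(D\) be its space of invariants in the generalized eigenspace of \(\tau\). This is a Weil--Deligne representation, filtered by Theorem \ref{filtration}. By exactness of \(J_Q\), we have \(N^jD\ne0\) in case (1), and \(\rho\) is a subquotient of \(D\) in case (2).

We claim that every irreducible \(W_E\)-constituent \(\rho'\) of \(\operatorname{gr}^tD\) occurs in
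\[r^t\circ\phi_\tau^\FS\cong(r^t\circ\phi_\sigma^\FS)\otimes|\cdot|^{-t}.\]
Suppose not. By the density theorem, some \(x\in\CC[W_E]\) acts as \(1\) on \(\rho'\) and as \(0\) on the constituents of \(r^t\circ\phi^\FS_\tau\). The non-leading coefficients of \(H_x^t\) then act nilpotently on \(D\), and they commute with \(x\). So \(H_x^t(x)=0\) makes \(x\) nilpotent on \(\operatorname{gr}^tD\), a contradiction.

Now let \(\Sp_m(\rho_0)\) be any subquotient of \(D^{\mathrm{Fss}}\). It inherits a decreasing filtration by Weil--Deligne subrepresentations. Its only nonzero subrepresentations are the sums \(\rho_0|\cdot|^j\oplus\dots\oplus\rho_0|\cdot|^m\). By the claim, there are therefore real numbers \(s\le t\) such that
\begin{equation}\label{ends}
\rho_0\text{ occurs in }r^s\circ\phi_\tau^\FS,\qquad\rho_0|\cdot|^m\text{ occurs in }r^t\circ\phi_\tau^\FS.
\end{equation}
Let \(e\) be the exponent of \(\rho_0\). Then \(e+s\) and \(e+m+t\) are exponents in \(r\circ\phi_\sigma^\FS\). Hence \(m\le m+t-s\le m(\pi)\), which proves (1).

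Suppose \(\pi\) is parametrized. Then \(r\circ\phi_\pi=\bigoplus_ur^u\circ\phi_\pi\). The exponents of each indecomposable summand of \(r^u\circ\phi_\pi\) are symmetric about \(c_u=-u-d/2\). As \(c_s\ge c_t\), we have \(c_s\ge e+m/2\) or \(c_t\le e+m/2\).

In the first case, use \eqref{ends} to choose an indecomposable summand of \(r^s\circ\phi_\pi\) containing \(\rho_0\). By symmetry it contains the exponent \(2c_s-e\ge e+m\), so it has \(\Sp_m(\rho_0)\) as a subquotient. In the second case, choose an indecomposable summand of \(r^t\circ\phi_\pi\) containing \(\rho_0|\cdot|^m\). It contains the exponent \(2c_t-e-m\le e\), and the same conclusion follows. This proves (2).
\end{proof}

\section{Congruence relations}\label{Sec--Congruence}

We return to the notation of the introduction. Put \(\eta=-\mu\) and \(H_x=H_{\eta,x}\). We let \(G(\Qp)\) act on cohomology on the left, which is why \(-\mu\) appears where \cite{vdH} has \(\mu\).

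Let \(S=\varprojlim_{K_p}\Sh_K^\diamondsuit\), and let \(Z_K\) be the closure of the image of \(Z_\sG(\Q)\cap K\) in \(K_p\). Then \(S\to\Sh_K^\diamondsuit\) is a torsor under \(K_p/Z_K\). The group \(Z_K\) is trivial for Hodge type data. In general it is pro-\(p\) once \(K^p\) is small enough, by Chevalley's theorem on units.

Our global input is \cite[Theorem I]{DHKZ2}, together with the axioms of \cite[Definition 5.4]{Kim} verified there. It provides a v-stack \(\Igs\) over \(\mathbb F_p\), a map \(\overline\pi\colon\Igs\to\Bun_G\), and an isomorphism
\[S\cong\Igs\times_{\Bun_G}\Gr_\eta,\]
under which \(G(\Qp)\) and the absolute Frobenius of \(S\) act through the second factor. It is valid on the whole Shimura variety, and not just on the good reduction locus. Passing to quotients gives
\begin{equation}\label{igusa}
[S/G(\Qp)]^\natural\cong\Igs_k\times_{\Bun_G}Y_\eta.
\end{equation}

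\begin{prop}\label{global}
For \(\Ff=\overline\pi_*\one\in\Dd(\Bun_G)\), we have \(M^i(\eta,\Ff)\cong\HH^i\), compatibly with \(G(\Qp)\), \(W_E\) and \(N\).
\end{prop}
\begin{proof}
The map \(h_2\) is cohomologically smooth and \(h_1\) is proper. So by \eqref{igusa} and smooth base change, \(A=h_{1!}h_2^*\Ff\) is the direct image of \(\one\) along \([S/G(\Qp)]^\natural\to BG(\Qp)\times\Div\). Since \(BK_p\to BG(\Qp)\) is \'etale, \(A^{K_p}\) is the direct image of \(\one\) along \([S/K_p]^\natural\to\Div\). The map \([S/K_p]\to\Sh_K^\diamondsuit\) is a gerbe under the profinite group \(Z_K\), which has no higher rational cohomology. Thus \(A^{K_p}\cong h(\Sh_K)\). These isomorphisms are compatible with change of level and with translation by \(G(\Qp)\). Now apply Proposition \ref{existence}.
\end{proof}

\begin{thm}\label{main}
Let \((\sG,\sX)\) be of abelian type, and let \(\ell\) be any prime.
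\begin{enumerate}
\item For all \(x\in\CC[W_E]\), we have \(H_x(x)=0\) on \(\HH^i\).
\item If an irreducible \(\pi\) is a subquotient of \(N^j\HH^i\), then \(j\le m(\pi)\). In particular, \(N^j=0\) on \(\HH^i(K_p)\) if \(j>m(\pi)\) for all irreducible \(\pi\) with \(\pi^{K_p}\neq0\).
\item If \(\pi\) is parametrized and \(\pi\boxtimes\rho\) is a subquotient of \(\HH^i\), then every indecomposable summand of \(\rho^{\mathrm{Fss}}\) is a subquotient of \(r\circ\phi_\pi\).
\item Suppose that \(\ell\neq p\) and that \(Z_K\) is pro-\(p\). For every \(\Z_\ell[\sqrt p]\)-algebra \(\Lambda\) and every \(w\in W_E\), we have \(H_w(w)=0\) on \(R\Gamma(\Sh_{K,\overline E},\Lambda):=R\Gamma(\Sh_{K,\overline E},\Z_\ell)\otimes^{\mathrm L}\Lambda\).
\end{enumerate}
\end{thm}
\begin{proof}
The \(K_p\)-invariants of \(\HH^i\) are the Weil--Deligne representation \(\HH^i(K_p)\). So (1)--(3) follow from Proposition \ref{global}, Proposition \ref{local ES} and Theorem \ref{monodromy}. For the last claim of (2), note that a smooth representation with nonzero \(K_p\)-invariants has an irreducible subquotient with nonzero \(K_p\)-invariants.

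For (4), first let \(\Lambda=\Z_\ell[\sqrt p]/\ell^m\). The proof of Proposition \ref{global} applies to \'etale sheaves of \(\Lambda\)-modules, as \(Z_K\) is pro-\(p\). The complex \(A\) is bounded below, so its derived \(K_p\)-invariants commute with pullback to \(C\). They are therefore \(R\Gamma(\Sh_{K,\overline E},\Lambda)\), and Remark \ref{integral} gives the relation. An endomorphism of a perfect complex of \(\Z_\ell[\sqrt p]\)-modules vanishes if it does so modulo every \(\ell^m\). The general case follows by extension of scalars.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro parahoric}]
An element of the Hecke algebra of \(K_p\) is determined by its action on simple modules. So by Lemma \ref{parahoric}(1) and its proof, the image of \(H_w\) at level \(K_p\) is given by Haines' Satake parameters, as in \cite[\S5]{vdH}. By \eqref{basis}, \(I_{\widetilde E}\) acts trivially on \(V\). Hence this image is \((X-1)^{\dim V}\) when \(w\in I_{\widetilde E}\). By Theorem \ref{main}(1), such \(w\) acts unipotently on \(\HH^i(K_p)\). It also acts with finite order, hence trivially. This proves (1). Parts (2) and (3) follow from Theorem \ref{main}(2)--(3) and Lemma \ref{parahoric}.
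\end{proof}

We end by showing that \(\widetilde E\) cannot be avoided.

\begin{prop}\label{sharp}
Suppose that \(\Sh_K\) is proper and \(K_p\) is parahoric. For every \(\ell\), the kernel of the action of \(I_E\) on \(\bigoplus_i\HH^i(K_p)\) is exactly \(I_{\widetilde E}\).
\end{prop}
\begin{proof}
Let \(\check X\) be the compact dual. The standard principal bundle gives a map \(\Sh_K\to[\check X/G_{\mathrm{ad}}]\) defined over \(E\) \cite[\S III.4]{Mil}. The geometric cohomology of \(\check X\) is the quotient of that of \([\check X/G_{\mathrm{ad}}]\) by the ideal generated by \(\mathrm H^{>0}(BG_{\mathrm{ad}})\). These classes vanish on \(\Sh_K\), because the bundle is flat over \(\CC\). We obtain a Galois equivariant ring map
\[\mathrm H^*_{\et}(\check X_{\overline E},\Q_\ell)\to\mathrm H^*_{\et}(\Sh_{K,\overline E},\Q_\ell).\]
It is nonzero in degree \(2d\), since the canonical bundle of \(\Sh_K\) is ample. So it is injective, by Poincar\'e duality on \(\check X\). Up to Tate twists, the Galois group permutes the Schubert classes as it permutes the weights of \(V\). Hence the kernel is contained in \(I_{\widetilde E}\), and Theorem \ref{intro parahoric}(1) gives equality.
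\end{proof}

\begin{rmk}
Let \(B\) be a totally indefinite quaternion division algebra over a real quadratic field in which \(p\) ramifies. Let \(\sG\) be the group of units of \(B\) whose reduced norm lies in \(\mathbb G_{m,\Q}\). This gives proper surfaces of PEL type with \(E=\Qp\). Inertia exchanges the two factors of \(\check X_{\overline E}=\mathbb P^1\times\mathbb P^1\). By the proof above, it has the eigenvalue \(-1\) on \(\mathrm H^2\) at every level, and so does not act unipotently.
\end{rmk}

\appendix

\section{The \'etale and Hyodo--Kato realizations}\label{App}

The realizations we need are available on the category \(\RigDA(C)\) of rational rigid analytic motives \cite{AGV}, so we first compare it with \(\Dd(C)\). Let \(\xi'\colon\DA(k)\to\RigDA(C)\) be the functor which sends the special fibre of a smooth formal \(W(k)\)-scheme to its generic fibre over \(C\). By \cite[\S\S3.7--3.8]{AGV} and \cite[\S4]{BGV}, it identifies \(\RigDA(C)\) with the modules over \(\xi'_*\one=\one\oplus\one(-1)[-1]\), the second summand again being given by the class of \(p\). Sending a smooth rigid space to its Berkovich motive defines a Galois equivariant symmetric monoidal functor \(\mathsf B\colon\RigDA(C)\to\Dd(C)\).

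\begin{lem}\label{comparison}
There is a Galois equivariant monoidal isomorphism \(\mathsf B\xi'\cong\xi\), and \(\mathsf B\) is an equivalence.
\end{lem}
\begin{proof}
The first claim is a variant of \cite{Vez}. Let \(\mathfrak Y\) be a smooth formal \(W(k)\)-scheme with special fibre \(Y\). On perfectoid \(C\)-algebras \(R\), consider the arc-sheaves associated with
\[\mathfrak Y(R^\circ)\to Y(R^\circ/R^{\circ\circ})\leftarrow Y(R^{\flat\circ})\to Y(R^\flat).\]
This diagram is compatible with products and with automorphisms of \(C\). Its outer terms define \(\mathsf B\xi'\) and \(\xi\). The first two maps are surjective by smoothness. In local \'etale coordinates, their \v Cech nerves consist of products of the source with open polydiscs. So they induce isomorphisms of motives. The last map is defined for every smooth \(Y/k\), and is an isomorphism of arc-sheaves if \(Y\) is proper. Such \(Y\) generate \(\DA(k)\) up to twists, which gives the first claim.

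Consequently, \(\mathsf B\) is extension of scalars along a map of algebras \(\xi'_*\one\to\xi_*\one\). This map preserves the class of \(p\), so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
By Lemma \ref{comparison}, it suffices to construct the data on compact objects of \(\RigDA(C)\), and to extend them by filtered colimits. Compact objects and their morphisms descend to finite extensions of \(\Qp\) \cite[Theorem 2.8.15]{AGV}. The descent datum in Definition \ref{realization}(a) is as follows. The motive \(w^*\xi'M\) is the image under \(\xi'\) of a Frobenius twist of \(M\), and this twist is identified with \(M\) by the relative Frobenius.

Suppose \(\ell\ne p\). Let \(\Rr\) be the \(\ell\)-adic realization \cite{BV}, with scalars extended along \(\iota\). Fix \(\Z_\ell(1)\cong\Z_\ell\), and let \(t_\ell\colon W_{\Qp}\to\Z_\ell(1)\) be the Kummer cocycle of a compatible system of \(\ell\)-power roots of \(p\). By Grothendieck's monodromy theorem, a small open subgroup of inertia acts on \(\Rr(M)\) by \(\exp(t_\ell(\cdot)N)\), for a natural derivation \(N\). Put \(u_w=\exp(-t_\ell(w)N)\circ w\). This is the usual construction of \(\WD\), so (b) holds. The statement for algebraic varieties follows from Huber's comparison theorem. Finally, \(\Rr\xi'\) is \'etale cohomology over \(k\). There \(N=0\) and the absolute Frobenius acts trivially, which is (a).

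Suppose \(\ell=p\). We use the overconvergent Hyodo--Kato cohomology of Colmez--Nizio\l\ \cite[\S5]{CN}, which has the following properties.
\begin{itemize}
\item It extends to a monoidal functor from compact objects of \(\RigDA(C)\) to complexes of \((\phi,N)\)-modules over \(\Qp^{\mathrm{nr}}\) with finite-dimensional cohomology. Its composite with \(\xi'\) is canonically rigid cohomology with its Frobenius \cite[\S3]{BKV}, \cite[\S4]{BGV}.
\item It is semilinearly functorial in \(\Gal(\overline\Q_p/\Qp)\), and the resulting action is smooth for compact motives defined over \(E\) \cite[\S5]{CN}, \cite[\S3]{BKV}, \cite[\S5.2]{Cao}.
\item For a smooth variety \(X/E\), it agrees with algebraic Hyodo--Kato cohomology \cite{Sha}, and hence with \(D_{\mathrm{pst}}(\mathrm H^*_{\et}(X_{\overline E},\Qp))\) \cite{Bei}, functorially in \(X\).
\end{itemize}
Let \(\Rr(M)\) be the Hyodo--Kato cohomology of \(M^\vee\), with scalars extended along \(\iota\). Put \(u_w=w\circ\phi^{-\deg w}\), which is linear and monoidal. The relation \(N\phi=p\phi N\) gives \(u_wN=|w|Nu_w\). This is Fontaine's construction of \(\WD\), so we get (b) and the statement for algebraic varieties. On rigid cohomology, \(\phi\) is by definition base change along the Frobenius of \(k\), followed by pullback along the relative Frobenius. This is (a).
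\end{proof}

\begin{thebibliography}{DHKZ26}

\bibitem[Ayo07]{Ayo} J.~Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique (II)}, Ast\'erisque 315 (2007).
\bibitem[AGV22]{AGV} J.~Ayoub, M.~Gallauer, A.~Vezzani, \emph{The six-functor formalism for rigid analytic motives}, Forum Math. Sigma 10 (2022).
\bibitem[BV18]{BV} F.~Bambozzi, A.~Vezzani, \emph{Rigidity for rigid analytic motives}, arXiv:1810.04968.
\bibitem[Bei13]{Bei} A.~Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).
\bibitem[BGV23]{BGV} F.~Binda, M.~Gallauer, A.~Vezzani, \emph{Motivic monodromy and \(p\)-adic cohomology theories}, arXiv:2306.05099.
\bibitem[BKV22]{BKV} F.~Binda, H.~Kato, A.~Vezzani, \emph{On the \(p\)-adic weight-monodromy conjecture for complete intersections in toric varieties}, arXiv:2207.00369.
\bibitem[BR94]{BR} D.~Blasius, J.~Rogawski, \emph{Zeta functions of Shimura varieties}, in: Motives, Proc. Sympos. Pure Math. 55 (1994).
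\bibitem[BG02]{BG} A.~Braverman, D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem[Cao25]{Cao} K.~Cao, \emph{A weight structure on rigid analytic motives over a field}, arXiv:2509.16683.
\bibitem[Cas80]{Cas} W.~Casselman, \emph{The unramified principal series of \(p\)-adic groups I}, Compositio Math. 40 (1980).
\bibitem[CN19]{CN} P.~Colmez, W.~Nizio\l, \emph{On \(p\)-adic comparison theorems for rigid analytic varieties, I}, arXiv:1905.04721.
\bibitem[DHKZ24]{DHKZ1} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem[DHKZ26]{DHKZ2} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[FC90]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[FS21]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
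\bibitem[Hai15]{Hai} T.~Haines, \emph{On Satake parameters for representations with parahoric fixed vectors}, Int. Math. Res. Not. (2015).
\bibitem[Ham22]{Ham} L.~Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shahidi's constant term formula}, arXiv:2209.08175.
\bibitem[HKW22]{HKW} D.~Hansen, T.~Kaletha, J.~Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[HM24]{HM} C.~Heyer, L.~Mann, \emph{6-functor formalisms and smooth representations}, arXiv:2410.13038.
\bibitem[vdH24]{vdH} T.~van den Hove, \emph{The stack of spherical Langlands parameters}, with an appendix by S.~Cotner, arXiv:2409.09522.
\bibitem[KL87]{KL} D.~Kazhdan, G.~Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).
\bibitem[Kim25]{Kim} D.~Kim, \emph{On the uniqueness and functoriality of Igusa stacks}, preprint, 2025.
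\bibitem[Kon03]{Kon} T.~Konno, \emph{A note on the Langlands classification and irreducibility of induced representations of \(p\)-adic groups}, Kyushu J. Math. 57 (2003).
\bibitem[Kos21]{Kos} T.~Koshikawa, \emph{Eichler--Shimura relations for local Shimura varieties}, arXiv:2106.10603.
\bibitem[Kot90]{Kot} R.~Kottwitz, \emph{Shimura varieties and \(\lambda\)-adic representations}, in: Automorphic forms, Shimura varieties, and \(L\)-functions I, Academic Press, 1990.
\bibitem[Laf18]{Laf} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
\bibitem[Lee20]{Lee} S.~Y.~Lee, \emph{Eichler--Shimura relations for Shimura varieties of Hodge type}, arXiv:2006.11745.
\bibitem[Li23]{Li} Q.~Li, \emph{Compatibility of semisimple local Langlands parameters with parahoric Satake parameters}, Manuscripta Math. (2023).
\bibitem[Lus95]{Lus} G.~Lusztig, \emph{Classification of unipotent representations of simple \(p\)-adic groups}, Int. Math. Res. Not. (1995).
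\bibitem[Mil90]{Mil} J.~Milne, \emph{Canonical models of (mixed) Shimura varieties and automorphic vector bundles}, in: Automorphic forms, Shimura varieties, and \(L\)-functions I, Academic Press, 1990.
\bibitem[Sch24]{Sch1} P.~Scholze, \emph{Berkovich motives}, arXiv:2412.03382.
\bibitem[Sch25]{Sch2} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
\bibitem[Sha25]{Sha} X.~Shao, \emph{Hyodo--Kato cohomology in rigid geometry: some foundational results}, arXiv:2502.13315.
\bibitem[Sol23]{Sol} M.~Solleveld, \emph{On unipotent representations of ramified \(p\)-adic groups}, Represent. Theory 27 (2023).
\bibitem[Var24]{Var} I.~Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when \(\ell\neq p\)}, Forum Math. Sigma 12 (2024).
\bibitem[Vez16]{Vez} A.~Vezzani, \emph{Rigid cohomology via the tilting equivalence}, arXiv:1611.05647.
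\bibitem[Wu21]{Wu} Z.~Wu, \emph{\(S=T\) for Shimura varieties and moduli spaces of \(p\)-adic shtukas}, preprint, 2021.
\bibitem[XZ19]{XZ} L.~Xiao, X.~Zhu, \emph{On vector-valued twisted conjugation invariant functions on a group}, Proc. Sympos. Pure Math. 101 (2019).
\bibitem[Zhu15]{Zhu} X.~Zhu, \emph{The geometric Satake correspondence for ramified groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\end{thebibliography}

\end{document}
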